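\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mc}{\mathcal}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\hol}{\mathrm{hol}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Loc}{Loc}
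\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\MTM}{MTM}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ins}{ins}
\DeclareMathOperator*{\colim}{colim}

\title{Moduli of $G$-local systems have Hodge-theoretic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a smooth projective complex variety $X$ of any dimension, the cohomology of the moduli stack of flat $G$-bundles with coefficients in tautological bundles defines $D$-modules on the powers of $X$. We prove that these are regular holonomic for $G=\GL_r$, and unions of regular holonomic modules for every reductive $G$. Their simple constituents are defined over number fields and are direct factors of rational variations of Hodge structure. This extends Simpson's theorem on rigid local systems from the isolated points of the moduli stack to the whole stack. In particular, for $\GL_r$ the coherent cohomology groups of tautological bundles are finite-dimensional.
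\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the topology of algebraic varieties is to decide which local systems occur in the cohomology of families of varieties. Simpson conjectured in \cite{Si92} that every isolated point of the moduli space of local systems on a smooth projective variety $X$ does so. His evidence was a theorem: such a \emph{rigid} local system is defined over a number field, and it is a direct factor of a polarizable $\QQ$-variation of Hodge structure (\cite[Theorem 5]{Si92}).

Much has since been learned about isolated points. On punctured curves the conjecture was proved by Katz \cite{Ka} for $\GL_r$ and by F\ae rgeman \cite{Fa} for reductive $G$. In any dimension, cohomologically rigid local systems are integral, by Esnault--Groechenig \cite{EG} for $\GL_r$ and Klevdal--Patrikis \cite{KP} for reductive $G$. Components of positive dimension have mostly been studied point by point. De Jong and Esnault \cite{dJE} produce $\ell$-adic points of the moduli space for every $\ell$, while Landesman and Litt \cite{LL} show that the points of geometric origin need not be dense.

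The Langlands program for curves suggests looking instead at the cohomology of the moduli stack with coefficients in its tautological bundles. Over a finite field this is expected to be the cohomology of shtukas (\cite{LZ}, \cite{AGKRRV}). The construction makes sense for $X$ of any dimension, where no automorphic counterpart is known. We prove that Simpson's theorem holds for it.

\begin{defn}
Let $X$ be a connected smooth projective variety over $\CC$, let $G$ be a connected reductive group, and let $\cM_G$ be the derived moduli stack of $G$-bundles with flat connection on $X$. A finite-dimensional representation $V$ of $G^n$ defines a vector bundle $\cV$ on $X^n\times\cM_G$ with a flat connection along $X^n$. For $V=V_1\boxtimes\dots\boxtimes V_n$, its fiber at $(x_1,\dots,x_n,\sigma)$ is $\bigotimes_i (V_i)_{\sigma,x_i}$. We set
\[
\cH_V=R\mathrm{pr}_{X^n*}\cV .
\]
This is a complex of $D$-modules on $X^n$, and we write $\cH^i_V$ for its cohomology sheaves.
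\end{defn}

\begin{thm}\label{main}
Let $X$, $G$ and $V$ be as above, and let $i\in\ZZ$.
\begin{enumerate}
\item $\cH^i_V$ is a union of regular holonomic submodules. If $G=\GL_r$, it is itself regular holonomic.
\item Every simple subquotient of $\cH^i_V$ is the minimal extension of a local system $L$ on a smooth locally closed subvariety of $X^n$, where $L$ is defined over a number field, has quasi-unipotent local monodromy, and is a direct factor of a polarizable $\QQ$-variation of Hodge structure.
\end{enumerate}
\end{thm}

Taking fibers, we see that each group $H^i(\cM_{\GL_r},(V_1)_{x_1}\otimes\dots\otimes (V_n)_{x_n})$ is finite-dimensional. This is special to the de Rham moduli stack. The Betti and Dolbeault stacks have an infinite-dimensional ring of functions as soon as the moduli space has positive dimension.

\begin{rmk}
Let $\sigma$ be $G$-irreducible and rigid. Its connected component in $\cM_G$ is a nilpotent thickening of the classifying stack of its centralizer. Hence, for any representation $W$ of $G$ and any irreducible summand $L$ of $W_\sigma$, the local system $L\boxtimes L^\vee$ is a subquotient of $\cH^0_{W\boxtimes W^\vee}$. Thus Theorem \ref{main} contains Simpson's theorem.

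For $G=\Gm$, the Fourier transform of Laumon \cite{La} and Rothstein \cite{Ro} expresses the $\cH_V$ through the fibers of sums of Albanese maps, so in general they can be regarded as a non-abelian substitute for the Albanese variety. For curves, computations of this kind go back to Arinkin \cite{Ar01}, and the $\cH_V$ are now governed by the geometric Langlands equivalence \cite{GR}, which we do not use. Holonomicity agrees with the duality of branes proposed in \cite{KW}; see \cite{Sc} for abelian varieties.
\end{rmk}

\begin{rmk}
If $X$ is defined over $\overline\QQ$, then so is $\cH_V$ as an algebraic $D$-module. The local systems $L$ of Theorem \ref{main} are then defined over $\overline\QQ$ on both sides of the Riemann--Hilbert correspondence, and Simpson's standard conjecture \cite{Si90} predicts that they come from geometry. We do not prove this, which would imply his conjecture on rigid local systems. Nor do we prove that they are integral.
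\end{rmk}

\subsection{Overview of the proof}

The general case reduces to $G=\GL_r$. The first half of the proof shows that $\cH^i_V$ is holonomic. Degenerating connections to Higgs bundles gives a filtration of $\cH_V$, but it grows too quickly, because functions on the Hitchin base $\A$ act on the graded pieces. We therefore filter $\cH_V\otimes\CC[b_1,\dots,b_N]$ instead, with $N=\dim\A$, in such a way that the $b_i$ degenerate to Hitchin functions. The graded pieces are then the cohomology of a $\mathbb{G}_a^N$-torsor over the Higgs moduli stack, which plays the role of the universal vector extension of an abelian variety.

In \S\ref{growth} we reduce holonomicity to a bound on the dimension of a support. In \S\ref{twisting} we twist Higgs bundles by characters of finite order of their spectral varieties, and in \S\ref{holonomic} we use this symmetry to prove the bound. Bounding supports by means of the Picard group of a spectral curve is an idea of Arinkin \cite{Ar11}, and Lemma \ref{delta} is a relative of Ng\^o's $\delta$-regularity \cite{Ng}.

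The second half shows that the $\cH_V$ are canonical. In \S\ref{localization} we assemble them into a single object and characterize it using only holonomic modules, closed embeddings and local systems. This relies on a localization theorem, due for curves to Gaitsgory and Rozenblyum (see \cite[\S4]{Ga}), and on a construction of Drinfeld, V.~Lafforgue and Zhu \cite{LZ}. It follows that every symmetry of these data fixes $\cH_V$. In \S\ref{symmetries} we apply three symmetries. Rescaling exponential factors gives regularity, $\mathrm{Aut}(\CC)$ gives number fields, and Simpson's circle action gives Hodge structures.

\section{Notation}

Until \S\ref{deduction} we take $G=\GL_r$ and write $\cM=\cM_G$. Let $\cM_\Hod\to\A^1$ be the derived stack of rank $r$ bundles with flat $\hbar$-connection which are semistable with vanishing rational Chern classes. Its derived fibers at $\hbar=1$ and $\hbar=0$ are $\cM$ and the stack $\cM_\Dol$ of Higgs bundles. The bundles $\cV$ extend to $\cM_\Hod$, with an $\hbar$-connection. The group $\Gm$ acts by scaling, and $\hbar$ has weight $1$.

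We use the following results of Simpson (\cite[\S6]{Si94}, \cite[\S\S4, 10]{Si97}). The classical truncations of $\cM_\Hod$ and $\cM_\Dol$ have good moduli spaces $M_\Hod$ and $M$, which are quasi-projective with equivariant ample line bundles. We write $q$ for the maps to them; $q_*$ is exact and preserves coherence. Every point of $M_\Hod$ has a limit under $t\in\Gm$ as $t\to0$. The Hitchin map
\[
h=(p_1,\dots,p_r)\colon M\to\A=\bigoplus_{m=1}^rH^0(X,\mathrm{Sym}^m\Omega^1_X),\qquad p_m=\tr\theta^m,
\]
is proper. It follows from the first of these results that the three stacks have finite cohomological dimension. Put $N=\dim\A$.

The K\"unneth components of the $\tr\theta^m$ define $h$ on the derived stack $\cM_\Dol$ as well. For $f\in\CC[\A]$, let $\delta(f)\in H^1(\cM_\Dol,\cO)$ be the obstruction to extending $f$ to $\cM_\Hod$ modulo $\hbar^2$. The map $\delta$ is a derivation. We use the same symbol for the resulting class in $H^1(M,\cO)$.

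For $Y$ smooth, $D(Y)$ is the DG category of left $D$-modules. We write $f^!$ for the derived $\cO$-module pullback and, for $f$ proper, $f_*$ for its left adjoint. Direct image to a point is written $C(Y,-)$. It is right exact, and $C(Y,\cO_Y)$ computes the homology of $Y$. The perverse $t$-structure is the usual one shifted so that $\cO_Y$ lies in degree $-\dim Y$; direct images under closed embeddings are exact for it. We write $h^*$ for the total dimension of cohomology.

\section{Growth estimates}\label{growth}

Our criterion for holonomicity is a variant of Bernstein's.

\begin{lem}\label{criterion}
Let $U$ be a connected smooth affine variety of dimension $d$, and let $P$ be a module over the ring $D_U$ of differential operators. Suppose that $P[b_1,\dots,b_N]$ has an exhaustive increasing filtration $\Phi_j$ with $\dim\Phi_j=O(j^{d+N})$, and that each member of a finite set of generators of $D_U[b]$ shifts the filtration by a bounded amount. Then $P$ is finitely generated and holonomic.
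\end{lem}

\begin{proof}
Let $W\subset D_U$ be a finite-dimensional subspace containing $1$, generators of $\cO(U)$, and vector fields generating $T_U$. For a finite-dimensional $P_0\subset P$ we have $W^jP_0\otimes\CC[b]_{\le j}\subset\Phi_{cj+c'}$, with $c$ independent of $P_0$. Hence
\[
\limsup_j\ j^{-d}\dim W^jP_0\le C
\]
with $C$ independent of $P_0$. In particular all finitely generated submodules are holonomic.

Now let $m$ be a non-zero element of any $D_U$-module, and let $Z$ be an irreducible component of its support. At the generic point of $Z$, filter $D_Um$ by the kernels of the powers of the ideal of $Z$. By Kashiwara's equivalence, the associated graded module is free over the symmetric algebra of the normal space. Choose in $W$ functions $x_i$ forming a transcendence basis of $\CC(Z)$, and vector fields $\xi_i$ forming a basis of the normal space. The elements $x^\alpha\xi^\beta m$ are then linearly independent, so $\dim W^jm\ge\binom{j+d}{d}$. Applying this to the successive quotients of a chain of submodules shows that $P$ has length at most $d!\,C$.
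\end{proof}

The next lemma is a standard consequence of the Bia\l ynicki-Birula decomposition.

\begin{lem}\label{bounded}
Let $Z\subset\PP(W)$ be locally closed and stable under a linear action of $\Gm$, and suppose that every point of $Z$ has a limit in $Z$ as $t\to0$. Then the weights of $H^*(Z,\mc F)$ are bounded below for every equivariant coherent sheaf $\mc F$.
\end{lem}

\begin{proof}
Write $W=\bigoplus W_w$, and stratify by the sets $\PP(W_{\ge w})\setminus\PP(W_{>w})$. It is enough to treat local cohomology along one stratum. A point of $\overline Z$ lies in $Z$ if and only if its limit does. So the stratum of $Z$ is covered by finitely many affine open sets $\{f\ne0\}\subset\PP(W)$, with $f$ a form on $W_w$, in each of which it is closed. On such an open set, extend $\mc F$ equivariantly to $\overline Z$ and resolve it by equivariant vector bundles. We are reduced to the local cohomology of $\cO$ along $\PP(W_{\ge w})$. Over the functions of weight $0$, this is spanned by monomials in the coordinates of positive weight and the inverses of those of negative weight.
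\end{proof}

Let $Y$ be a projective variety with a very ample divisor $H$. Let $v_1,\dots,v_N$ be variables of weight $-w<0$, acting on $\CC[u_1,\dots,u_N]$ by $v_i=\partial/\partial u_i$. Put $\mc R=\cO_Y\otimes\CC[\A]$, and let $\widehat{\mc R}$ be the $v$-adic completion of $\mc R[v]$ in the category of graded sheaves.

\begin{lem}\label{count}
Let $\mc K$ be a coherent graded $\widehat{\mc R}$-module such that the $\mc R[v]$-module $\gr_v\mc K$ has support of dimension at most $D$. Then for fixed $c$,
\[
\sum_{j'\le j}h^*\bigl(Y,(\mc K\otimes^L_{\CC[v]}\CC[u])_{j'}(cjH)\bigr)=O(j^D).
\]
\end{lem}

\begin{proof}
The Rees module of the $v$-adic filtration is coherent over $\widehat{\mc R}[s,v']/(v-sv')$, where $s$ has weight $0$. Tensor it over $\CC[v']$ with $\CC[u]$. This takes free modules to sums of shifts of $\mc R[s,u]$, so each weight space of the result is a bounded coherent complex on $Y\times\A^1_s$. Its fiber at any $s\ne0$ is the complex in the statement, and its fiber at $s=0$ is the one for $\gr_v\mc K$. By semicontinuity we may therefore replace $\mc K$ by a coherent bigraded $\mc R[v]$-module $\bigoplus\mc K_{p,l}$. Here $l$ is the degree in $v$, and the weight is $p-wl$.

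We use the following estimate. If $Z$ is projective and $\mc Q$ is a coherent graded $\cO_Z\otimes\CC[\A]$-module of dimension at most $D'$, then
\begin{equation}\label{est}
\sum_{p\le Cj}h^*(Z,\mc Q_p\otimes A)=O(j^{D'}),
\end{equation}
uniformly for $A$ a product of $O(j)$ line bundles from a fixed finite set. Indeed, such twists of a coherent sheaf of dimension $e$ on a projective scheme have $h^*=O(j^e)$. Apply this to $\mc Q_p$ for the finitely many small $p$. For large $p$ in a fixed residue class, apply it to the corresponding sheaf on $Z\times\mathrm{Proj}\,\CC[\A]$, which has dimension at most $D'-1$.

A free resolution shows that the bidegrees $(p,l)$ of $\mc K\otimes^L\CC[u]$ have $p$ bounded below and $l$ bounded above. Those of weight at most $j$ therefore have $p,|l|=O(j)$. Up to shifts, $\mc K\otimes^L\CC[u]$ is the local cohomology of $\mc K$ along $v=0$, whose $(p,l)$ component is the fiber of
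\[
\mc K_{p,l}\to R\mathrm{pr}_{Y*}\bigl(\widetilde{\mc K}_p(l)\bigr).
\]
Here $\widetilde{\mc K}_p$ is the sheaf on $Y\times\PP^{N-1}$ attached to $\bigoplus_l\mc K_{p,l}$. The first term matters for finitely many $l$, and for these we use \eqref{est} with $D'=D$. For the second we use \eqref{est} on $Y\times\PP^{N-1}$ with $D'=D-1$, and sum over $O(j)$ values of $l$.
\end{proof}

\section{Twisting Higgs bundles}\label{twisting}

In this section $k$ is the algebraic closure of a finitely generated extension of $\CC$, and we extend scalars to $k$. Since $k$ is abstractly isomorphic to $\CC$, Hodge theory applies to $k$-varieties. Fix $a\in\A(k)$ in the image of $h$. Let $F=h^{-1}(a)\subset M$, a projective scheme, and let $\mc F$ be the classical stack above it.

Let $\mc S\subset T^*X\times\A$ be the zero scheme of the universal characteristic polynomial, which takes values in $\mathrm{Sym}^r\Omega^1_X$. It is finite over $X\times\A$. Its reduced fiber $S$ over $a$ is the support in $T^*X$ of every Higgs bundle in $\mc F$. Each irreducible component $S_i$ dominates $X$, and it has a multiplicity $m_i\ge1$ determined by $a$. Let
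\[
\Gamma\subset H^1_{\text{\'et}}(S,\mu_\infty)
\]
be the maximal divisible subgroup. A divisible group acts trivially on any finite set and on any lattice, and it has no non-zero homomorphism to a finitely generated abelian group.

\subsection{Invariant sheaves}

If $\Gamma$ acts on a scheme by automorphisms $g_\chi$, we call a sheaf $\mc T$ \emph{invariant} when $g_\chi^*\mc T\cong\mc T$ for every $\chi\in\Gamma$. Put $Y=X^n$ and, for $m\ge0$,
\[
\mc G_m=q_*\bigl(\pi_m(\cO_{\cM_\Dol})\otimes\cV\bigr).
\]
This is a $\Gm$-equivariant coherent sheaf on $Y\times M$.

\begin{lem}\label{invariant}
The group $\Gamma$ acts on $F$. For all $x\in Y(k)$ and $l,m\ge0$, the sheaf $\Tor_l^{\cO_{Y\times\A}}(\mc G_m,k_{(x,a)})$ on $F$ is invariant.
\end{lem}

\begin{proof}
By proper base change, $\chi\in\Gamma$ extends to a rank one \'etale local system of $k$-vector spaces, of finite order, on $\mc S_U$ for some \'etale neighborhood $U$ of $a$. A point of $\cM_\Dol\times_\A U$ with values in a derived affine scheme $T$ is an $\cO$-module $\mc E$ on $T^*X\times T$ supported on $\mc S_T$. We can therefore form $\mc E\otimes_k\chi$ on the \'etale site.

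Since $\mc S_U$ is finite over $X\times U$, the local system $\chi$ is trivial \'etale locally on $X\times U$. So $\mc E\otimes\chi$ is a Higgs bundle, isomorphic to $\mc E$ \'etale locally on $X\times U$, and it has the same characteristic polynomial. At a geometric point the operation is the tensor product with a torsion line bundle on the support. By Riemann--Roch it preserves rational Chern characters, including those of subsheaves, and hence it preserves semistability.

We obtain an automorphism $g_\chi$ of $\cM_\Dol\times_\A U$ whose classical truncation lies over $U$, and the $g_\chi$ induce an action on $F$. The local trivializations of $\chi$ give $g_\chi^*\cV\cong\cV$ over an \'etale neighborhood of $(x,a)$ in $Y\times\A$. The same then holds for $\mc G_m$, and the lemma follows.
\end{proof}

Let $W$ be a connected smooth projective variety with an action of $\Gamma$. Put $J_W=\Pic^0(W)$, and let $\mc P$ be a Poincar\'e bundle. As $\Gamma$ acts trivially on $J_W$, we have
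\[
(g_\chi\times1)^*\mc P\cong\mc P\otimes L_\chi
\]
for a homomorphism $\chi\mapsto L_\chi$ from $\Gamma$ to $\Pic^0(J_W)$. The closure of its image is an abelian subvariety. We denote the dual surjection by $J_W\to J'_W$.

\begin{lem}\label{support}
Let $\mc T$ be an invariant coherent sheaf on $F$. There are finitely many equivariant maps $W\to F$, with $W$ as above, and finite sets $\Sigma_W\subset J'_W(k)$ with the following property. Let $\Omega\supset k$ be algebraically closed, and let $\mc L$ be an infinitely divisible line bundle on $F_\Omega$ with $H^*(F_\Omega,\mc T\otimes\mc L)\ne0$. Then for one of the $W$, the image of $\mc L|_W$ in $J'_W(\Omega)$ lies in $\Sigma_W$.
\end{lem}

\begin{proof}
Note that $\mc L|_W$ lies in $\Pic^0$, by divisibility. We use induction on the dimension of the support of $\mc T$. After filtering by powers of its ideal, we may suppose that $\mc T$ is a sheaf on its reduced support. Let $\pi$ be a functorial resolution of that support. The group $\Gamma$ acts on each connected component $W$ of the resolution. The cone of $\mc T\to R\pi_*\pi^*\mc T$ has invariant cohomology sheaves with smaller support, so it remains to treat an invariant sheaf $\mc T'$ on $W$.

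The line bundles in question lie in the support of $\Phi=R\mathrm{pr}_{J_W*}(\mc T'\otimes\mc P)$, and invariance gives $\Phi\otimes L_\chi\cong\Phi$. Let $Z$ be a resolution of an irreducible component of the support of a cohomology sheaf of $\Phi$. The pullback of that sheaf to $Z$, modulo torsion, has some rank $\rho>0$. Taking determinants shows that $L_\chi^{\rho}|_Z$ is trivial for all $\chi$. As $\Gamma$ is divisible, every $L_\chi|_Z$ is trivial. Hence $Z$ maps to a point of $J'_W$.
\end{proof}

\subsection{The obstruction classes}

We now show that $J'_W$ detects every direction in which the point $a$ moves.

\begin{lem}\label{delta}
Let $W\to F$ be an equivariant map, with $W$ as above, and let $\partial$ be a $\CC$-derivation of $k$. There is a linear form $\eta$ on $H^1(W,\cO)=\Lie J_W$, factoring through $\Lie J'_W$, such that
\[
\eta\bigl(\delta(f)|_W\bigr)=\partial\bigl(f(a)\bigr)\qquad\text{for all }f\in\CC[\A].
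\]
\end{lem}

\begin{proof}
Both sides are derivations in $f$, so it suffices to treat the values $p_m(x)$ at general points $x\in X(k)$. Let $S_\bullet\to S$ be a hypercovering by smooth projective varieties, whose term $S^{(0)}$ in degree $0$ is the disjoint union of resolutions of the $S_i$; write $S^{(1)}$ for the next term. Let $\lambda$ be the Liouville form on $T^*X$. By \cite[\S8.2]{De},
\[
P:=\mathrm{im}\bigl(H^1(S,\QQ)\to H^1(S^{(0)},\QQ)\bigr)
\]
is the equalizer of the two maps to $H^1(S^{(1)},\QQ)$. Write $\mathbf m$ for multiplication by $m_i$ on the $i$-th component of $S^{(0)}$.

\emph{Step 1: the derivative of $a$.} Pull $d\lambda$ back to a section of $\Omega^2_{S^{(0)}/\CC}$. Its image in $\Omega^2_{S^{(0)}/k}$ vanishes, because global $1$-forms are closed. So it defines an element of $\Omega^1_{k/\CC}\otimes H^0(\Omega^1_{S^{(0)}/k})$, which we contract with $\partial$ to get a $1$-form $\omega$. The construction is functorial, so the two pullbacks of $\omega$ to $S^{(1)}$ agree. Thus $\omega\in P^{1,0}$.

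Let $X^\circ\subset X$ be a dense open set over which $S$ is \'etale, with preimage $S^\circ$. If $\lambda=\sum\xi_l\,dx_l$ in coordinates defined over $\CC$, then $\omega=\sum\partial(\xi_l)\,dx_l$ on $S^\circ$. At $a$ we have $p_m(x)=\sum_{y\mapsto x}m_y\lambda_y^m$, where $m_y$ is the multiplicity at $y$. Hence
\begin{equation}\label{da}
\partial\bigl(p_m(x)\bigr)=m\sum_{y\mapsto x}\lambda_y^{m-1}(\mathbf m\omega)_y ,
\end{equation}
where $\partial$ is applied to the coefficients of $a$.

\emph{Step 2: a map to $J_W$.} On $S^\circ\times\mc F$ we have the bundle of generalized eigenspaces $E_y$. Fix points $y_i\in S_i^\circ$, and consider $\det E_y\otimes\det E_{y_i}^{-1}$ on $S_i^\circ\times\mc F$. The stabilizer of a closed point acts on it by a character that does not depend on $y$, and so is trivial. The line bundle therefore descends to $S_i^\circ\times F$ (\cite[Theorem 10.3]{Al}). Pulling back to $W$ gives a map $S^\circ\to J_W$, which extends to $c\colon S^{(0)}\to J_W$.

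Twisting by $\chi$ multiplies $\det E_y$ by $\chi_y^{m_i}$. So $c^*L_\chi\cong\chi^{m_i}\otimes\cO$ on $S_i^\circ$. The kernel of $\Pic(S^{(0)})\to\Pic(S^\circ)$ is finitely generated, so the same holds on $S^{(0)}$. Passing to Zariski closures, we find that
\[
c^*\colon H^1(J'_W,\QQ)\to H^1(S^{(0)},\QQ)
\]
has image $\mathbf mP$. It is a morphism of Hodge structures, so there is a $1$-form $\eta$ on $J'_W$ with $c^*\eta=\mathbf m\omega$.

\emph{Step 3: computation of $\delta$.} Choose a frame of the universal bundle on the first-order neighborhood of $x$, and write the $\hbar$-connection as $\hbar d+A$. Then $\tr A(x)^m$ extends $p_m(x)$. Changing the frame by $g$ adds $m\hbar\tr(\theta^{m-1}g^{-1}dg)$ modulo $\hbar^2$, with $\theta$ written in the new frame. Up to a universal sign, which we absorb into $\eta$, the class $\delta(p_m(x))$ is therefore represented by the cocycle $m\tr(\theta^{m-1}g^{-1}dg)$. We claim that for general $x$,
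\begin{equation}\label{dc}
\delta\bigl(p_m(x)\bigr)|_W=m\sum_{y\mapsto x}\lambda_y^{m-1}\,dc_y .
\end{equation}
There is nothing to prove if $W$ is a point. Otherwise we may check this on a smooth projective curve $T\to W$ for which $H^1(W,\cO)\to H^1(T,\cO)$ is injective. By semistable reduction, after replacing $T$ by a finite cover we may assume that it lifts to $\mc F$.

On $S^\circ\times T$, filter $E_y$ by the joint kernels of the powers of $\theta-\lambda_y$. These subsheaves are saturated, so they are subbundles outside codimension two, and hence everywhere after shrinking $X^\circ$. In frames adapted to the eigenspaces and to these filtrations, the cocycle is $m\sum_y\lambda_y^{m-1}\,d\log\det(g|_{E_y})$. This proves \eqref{dc}.

Applying $\eta$ to \eqref{dc} gives the right side of \eqref{da}.
\end{proof}

\section{Holonomicity}\label{holonomic}

We return to the ground field $\CC$. Choose $e\ge2$ divisible by $1,\dots,r$, and let $f_1,\dots,f_N$ be powers of the coordinates of $\A$, all of weight $e$. Give the variables $u_i$ and $v_i$ of \S\ref{growth} the weights $e-1$ and $1-e$. On the $v$-adic formal completion of $M\times\A^N_v$ we have the equivariant line bundle
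\[
\mc L=\exp\Bigl(\sum_i v_i\,\delta(f_i)\Bigr).
\]
Fix $m$, and put $\mc G=\mc G_m$ and
\[
\mc N=R\varprojlim_l\ R\mathrm{pr}_{Y*}\bigl(\mc G\otimes\mc L/(v)^l\bigr),
\]
the limit being taken in graded sheaves. Since $h$ is proper, $\mc N$ is a bounded complex with coherent cohomology over $\widehat{\mc R}$.

\begin{prop}\label{dimension}
For every $i$, the support of $\gr_vH^i(\mc N)$ has dimension at most $\dim Y+N$.
\end{prop}

\begin{proof}
Let $\widehat\cO$ be the complete local ring of $Y\times\A\times\A^N_v$ at a closed point with $v=0$. By Grothendieck's existence theorem, $\mc L$ is algebraic on the base change of $Y\times M\to Y\times\A$ to $\widehat\cO$. The completion of $\mc N$ is the cohomology of $\mc G\otimes\mc L$ on that scheme. Passing to $\gr_v$ preserves dimension, so we must bound $\dim\Lambda$, where $\Lambda=\widehat\cO/\mathfrak p$ and $\mathfrak p$ is a prime in the support of this completion.

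Let $\Omega$ be an algebraic closure of $\mathrm{Frac}\,\Lambda$, let $(x,a,v)$ be the tautological $\Omega$-point, and let $k\subset\Omega$ be the algebraic closure of $\CC(x,a)$. The derived fiber at $\mathfrak p$ is non-zero. Hence $H^*(F_\Omega,\mc T\otimes\mc L)\ne0$ for one of the sheaves $\mc T$ of Lemma \ref{invariant}. The bundle $\mc L$ is infinitely divisible, as one sees by dividing $v$ by integers. By Lemma \ref{support} there is an equivariant $W\to F$ such that the image of $\mc L|_W$ in $J'_W(\Omega)$ is defined over $k$.

The continuous $\CC$-derivations of $\Lambda$ form a $\Lambda$-module of rank $\dim\Lambda$, and each is determined by its values on $x$, $a$ and $v$. Let $s$ be the transcendence degree of $\CC(a)$. The derivations that kill $x$ and $a$ form a submodule of corank at most $\dim Y+s$. Let $\partial'$ be one of them. It extends to a $k$-derivation of $\Omega$, and the derivative of the point $\mc L|_W\in J_W(\Omega)$ along it is $\sum_i\partial'(v_i)\,\delta(f_i)|_W$. This vector maps to zero in $\Lie J'_W\otimes\Omega$. Lemma \ref{delta} now gives
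\[
\sum_i\partial'(v_i)\cdot d\bigl(f_i(a)\bigr)=0\qquad\text{in }\Omega^1_{k/\CC}\otimes_k\Omega .
\]
The $d(f_i(a))$ span a space of dimension $s$. So $(\partial'v_i)_i$ lies in a fixed subspace of dimension $N-s$, and $\dim\Lambda\le(\dim Y+s)+(N-s)$.
\end{proof}

\begin{prop}\label{hol}
For $G=\GL_r$, each $\cH^i_V$ is holonomic.
\end{prop}

\begin{proof}
Let $\widetilde\cM\to\cM_\Hod$ be the stack classifying functions $b_1,\dots,b_N$ together with identifications $b_i=f_i$ on the derived zero locus of $\hbar$. It is an equivariant $\mathbb G_a^N$-torsor: locally $b_i=\tilde f_i+\hbar u_i$, with $\tilde f_i$ a lift of $f_i$. Its fiber at $\hbar=1$ is $\cM\times\A^N_b$. Its fiber at $\hbar=0$ is the torsor $\cM^\natural\to\cM_\Dol$ with class $(\delta(f_i))_i$, up to a sign that we absorb into the $v_i$.

Let $F_j$ be the weight $j$ part of the direct image of $\cV$ from $Y\times\widetilde\cM$ to $Y$. Multiplication by $\hbar$ gives maps $F_{j-1}\to F_j$ with colimit $\cH_V[b]$. The cone $\gr_j$ is the weight $j$ part of the direct image from $Y\times\cM^\natural$. Let $H\subset Y$ be a very ample divisor with complement $U$. For a large integer $c$ and $j\ge0$, define
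\[
\Phi_j=\mathrm{im}\bigl(H^i(Y,F_j(cjH))\to\Gamma(U,\cH^i_V)[b]\bigr).
\]
This filtration is exhaustive. The $b_i$ shift it by $e$. Functions and vector fields on $U$ with poles of order less than $c$ shift it by $1$, the latter by means of the $\hbar$-connection. The open sets $U$ cover $Y$, so by Lemma \ref{criterion} it suffices to show that $\dim\Phi_j=O(j^{\dim Y+N})$.

Only finitely many homotopy sheaves of the structure sheaf contribute to a given cohomological degree. Lemma \ref{bounded}, applied to $Y\times M_\Hod$, shows that the weights of $H^i(Y\times\cM_\Hod,\cV(lH))$ are bounded below for each $l$. The $u_i$ have positive weight, so the same is true for $\widetilde\cM$. It follows that
\[
\dim\Phi_j\le\sum_{j'\le j}\dim H^i\bigl(Y,\gr_{j'}(cjH)\bigr).
\]
The right side is bounded by finitely many similar sums, one for each relevant $\mc G=\mc G_m$, in which $\cM^\natural$ is replaced by the corresponding torsor $M^\natural\to M$.

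Translation by $z$ acts on $\CC[u]$ as $\exp(\sum z_iv_i)$. Hence $\cO_{M^\natural}=\mc L\otimes_{\CC[v]}\CC[u]$, and the direct image to $Y$ of $\mc G\otimes\cO_{M^\natural}$ is $\mc N\otimes^L_{\CC[v]}\CC[u]$. Proposition \ref{dimension} and Lemma \ref{count}, applied to the cohomology sheaves of $\mc N$, give the required bound.
\end{proof}

\section{A characterization by localization}\label{localization}

\subsection{The Ran category}

Consider the category whose objects are the surjections $\psi\colon I\to J$ of non-empty finite sets. A morphism from $I\to J$ to $I'\to J'$ is a factorization of the former into surjections $I\to I'\to J'\to J$. Following \cite[\S4]{Ga}, set
\[
\mc C=\colim_{I\to J}\ \Rep(G^I)\otimes D(X^J),
\]
a colimit of cocomplete DG categories. The transition functors restrict along $G^{I'}\to G^I$ and push forward along $X^J\to X^{J'}$. The category $\mc C$ is also the limit along their right adjoints. So an object $A$ has components $A_\psi$, and $A=\colim_\psi\ins_\psi(A_\psi)$, where $\ins_\psi$ is the structure functor.

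There is a continuous functor
\[
\Loc\colon\mc C\to\QCoh(\cM),\qquad\ins_\psi(V\otimes K)\mapsto C(X^J,K\otimes\cV|_{X^J}).
\]
For $\sigma\in\cM(\CC)$, let $\ev_\sigma$ be $\Loc$ followed by the fiber at $\sigma$. Let $\mathbf E\in\mc C$ be the value at $\cO_\cM$ of the right adjoint of $\Loc$. Then
\[
(V\otimes\mathbf E_\psi)^{G^I}=\cH_{V|_{G^J}} .
\]
Fix $x_0\in X$, and let $\mathbf 1\in\mc C$ be the delta module at $x_0$ with trivial $G$-action. Since $\Loc(\mathbf 1)=\cO_\cM$, there is a map $\mathbf 1\to\mathbf E$. Let $\mathbf Q$ be its cone.

For a commutative algebra $\mc A$ in $D(X)\otimes\QCoh(\cM)$, let $\int\mc A$ be the initial commutative $\cO_\cM$-algebra $B$ with a map $\mc A\to\cO_X\boxtimes B$. If $\mc A$ is connective, this is the algebra of functions on the derived scheme of flat sections of $\mathrm{Spec}\,\mc A$. The following formula for chiral homology is well known for curves.

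\begin{lem}\label{chiral}
We have $\int\mc A\cong\colim_{I\to J}C(X^J,\mc A^{\boxtimes I}|_{X^J})$.
\end{lem}

\begin{proof}
Since $X$ is connected, flat idempotents of $\cO_X\boxtimes B$ come from $B$. Hence $\int$ commutes with finite products. Adjoining a unit turns $\mc A$ into $\mc A\times\cO$, so we may compute $\int\mc A$ among non-unital algebras.

There is a natural map from the right side to the left, and both sides commute with sifted colimits. We may therefore take $\mc A=\mathrm{Sym}^{>0}P$, for which the left side is $\mathrm{Sym}^{>0}C(X,P)$. Let $K$ be a set with $m$ elements. The degree $m$ part of the right side consists of the $\mathrm{Aut}(K)$-coinvariants of
\[
\colim_{K\to I\to J}C(X^J,P^{\boxtimes K}|_{X^J}).
\]
Forgetting $I$ is cofinal, because the relevant comma categories are the twisted arrow categories of intervals in the partition lattice of $K$, and these are contractible. The remaining colimit has the final object $J=K$.
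\end{proof}

\begin{lem}\label{fibers}
We have $\ev_\sigma(\mathbf Q)=0$ for every $\sigma\in\cM(\CC)$.
\end{lem}

\begin{proof}
Let $\mc A$ be the algebra of functions on the scheme of isomorphisms between $\sigma$ and the universal $G$-bundle. By Peter--Weyl, $\ev_\sigma(\ins_\psi\mathbf E_\psi)=R\Gamma(\cM,C(X^J,\mc A^{\boxtimes I}|_{X^J}))$. Lemma \ref{chiral} gives
\[
\ev_\sigma(\mathbf E)=R\Gamma\bigl(\cM,{\textstyle\int}\mc A\bigr)=R\Gamma(\cM,\sigma_*\CC)=\CC .
\]
The map $\CC=\ev_\sigma(\mathbf 1)\to\ev_\sigma(\mathbf E)$ is split by the counit, so it is an isomorphism.
\end{proof}

\begin{lem}\label{countable}
On a derived affine scheme almost of finite type over $\CC$, let $P$ be a bounded above complex with countably generated cohomology. If its derived fibers at all $\CC$-points vanish, then $P=0$.
\end{lem}

\begin{proof}
If $P\ne0$, its restriction to the classical truncation is non-zero, and hence so is its fiber at the generic point of some integral subscheme $Z$. By generic freeness, the cohomology of $P|_Z$ becomes free after inverting countably many non-zero functions. As $\CC$ is uncountable, there is a $\CC$-point of $Z$ at which none of them vanishes, and the fiber there is non-zero.
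\end{proof}

\subsection{Locally constant objects}

Let $\mc C_\hol\subset\mc C$ be the full subcategory of objects whose components have ind-holonomic cohomology. It is given by the same colimit with $\Ind D^b_\hol(X^J)$ in place of $D(X^J)$, since these categories are left complete (\cite[\S1.1]{AGKRRV}). By Proposition \ref{hol}, it contains $\mathbf E$ and $\mathbf Q$.

Call an object of $\mc C$ \emph{locally constant} if each component is a union of vector bundles with flat connection, placed in degree $0$. An example is the value $\mathbf E_\sigma$ at $\CC$ of the right adjoint of $\ev_\sigma$.

\begin{lem}\label{lisse}
If $A\in\mc C$ is locally constant, then $R\Hom(\mathbf Q,A)=0$.
\end{lem}

\begin{proof}
Put $\pi=\pi_1(X,x_0)$ and $\mc B=[\Hom(\pi,G)/G]$. The de Rham functor and the universal Betti local system define $\Loc^B\colon\mc C_\hol\to\QCoh(\mc B)$, by the same formula as $\Loc$. Its fibers are again the functors $\ev_\sigma$. The components of $\mathbf Q$ are uniformly bounded above, so $\Loc^B(\mathbf Q)=0$ by Lemmas \ref{fibers} and \ref{countable}. It suffices to show that $A$ is in the image of the right adjoint of $\Loc^B$. For this we use the construction of \cite{LZ}.

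Locally constant objects form an ordinary category. Giving $A$ is the same as giving locally finite $\pi^I$-modules $H_I(V)$, functorial in $V\in\Rep(G^I)$ and compatible with surjections $I\to J$. As vector spaces, $H_I(V)=(V\otimes P)^G$ for a single $G$-module $P$.

For $\gamma\in\pi$, the action of $(\gamma,1)$ on $H_{\{1,2\}}(V\boxtimes W)$ is functorial in $W$. It therefore defines a $G$-equivariant automorphism $\rho_V(\gamma)$ of $V\otimes P$, which is multiplicative in $\gamma$. Using a set with three elements, we see that $\rho_V(\gamma)$ and $\rho_{V'}(\gamma')$ commute on $V\otimes V'\otimes P$, and that $\rho_{V\otimes V'}(\gamma)=\rho_V(\gamma)\rho_{V'}(\gamma)$. For trivial $V$, the operator $\rho_V(\gamma)$ is thus an invertible idempotent, hence the identity.

The matrix coefficients of the $\rho_V(\gamma)$ now make $P$ an equivariant module over $\cO(\Hom(\pi,G))$, that is, a quasi-coherent sheaf $\mc P$ on $\mc B$. We have $H_I(V)=\Gamma(\mc B,\cV\otimes\mc P)$ as $\pi^I$-modules. These modules are locally finite. Moreover, on a projective variety the de Rham functor preserves $R\Hom$ from a holonomic complex to a flat bundle. Hence the right adjoint of $\Loc^B$ takes $\mc P$ to $A$.
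\end{proof}

Let $\mc D(X^J)\subset D^b_\hol(X^J)$ denote the holonomic complexes, the regular ones, or the regular ones with quasi-unipotent local monodromy. Each class is stable under truncation and under $\Delta_*$ and $\Delta^!$ for diagonal maps $\Delta$. A \emph{symmetry} of $\mc D$ is a $t$-exact automorphism $\Theta$ of the diagram of DG categories $J\mapsto\mc D(X^J)$, with transition functors $\Delta_*$, that preserves the class of flat bundles and the delta module at $x_0$. We allow $\Theta$ to be semilinear for an automorphism of $\CC$.

\begin{prop}\label{fixed}
Suppose that all the $\cH^i_V$ belong to $\mc D$. Then $\Theta(\cH^i_V)\cong\cH^i_V$ for every symmetry $\Theta$ of $\mc D$.
\end{prop}

\begin{proof}
The symmetry extends to the left completions of the categories $\Ind\mc D(X^J)$, which are full subcategories of the $D(X^J)$. So it acts on a full subcategory of $\mc C$ containing $\mathbf 1$, $\mathbf E$ and all locally constant objects, and it fixes $\mathbf 1$. In the semilinear case we use the $\QQ$-structure of $\Rep(G)$.

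The object $\Theta^{-1}\mathbf E_\sigma$ is locally constant. By Lemma \ref{lisse}, $\ev_\sigma(\Theta\mathbf Q)^\vee=R\Hom(\Theta\mathbf Q,\mathbf E_\sigma)=0$. The complex $\Loc(\Theta\mathbf Q)$ is bounded above with countably generated cohomology, so it vanishes by Lemma \ref{countable}. Thus $R\Hom(\Theta\mathbf Q,\mathbf E)=0$.

The same argument applies to $\Theta^{-1}$ and to the identity. Hence $\mathbf E$ and $\Theta\mathbf E$ are both right orthogonal to $\mathbf Q$ and to $\Theta\mathbf Q$. Between any two of the objects $\mathbf E$ and $\Theta\mathbf E$ there is therefore a unique map under $\mathbf 1$, and so they are isomorphic. Now take components.
\end{proof}

\section{Three symmetries}\label{symmetries}

By Proposition \ref{hol}, $\cH^i_V$ has finitely many simple constituents. We apply Proposition \ref{fixed} three times, each time to a smaller class $\mc D$. The first two symmetries are defined on abelian categories, and they extend to $\mc D$ by Beilinson's theorem \cite{Be}.

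\begin{prop}\label{regular}
The module $\cH^i_V$ is regular.
\end{prop}

\begin{proof}
D'Agnolo and Kashiwara \cite[\S9]{DK} embed the holonomic complexes on a complex manifold $Z$ fully faithfully in the enhanced ind-sheaves, which live on $Z\times\mathbb R$, compatibly with proper direct images. By Mochizuki \cite{Mo22}, an $\mathbb R$-constructible enhanced ind-sheaf is in the image if and only if its pullbacks to all discs are. For projective $Z$, analytic and algebraic holonomic modules agree.

Let $c>0$. Multiplication by $c$ on $\mathbb R$ acts on enhanced ind-sheaves and commutes with direct and inverse images. On a disc it replaces each exponential factor $\varphi$ by $c\varphi$ and keeps the Stokes matrices, so it preserves the image of the embedding. It does not change the ordinary de Rham complex, so it is $t$-exact, and it fixes regular modules. It is thus a symmetry $\Theta_c$ of the holonomic class.

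By Proposition \ref{fixed}, the divisible group $\mathbb R_{>0}$ permutes the simple constituents of $\cH^i_V$, and so it fixes each of them. The exponential factors of a constituent along any curve form a finite set stable under scaling. They therefore vanish.
\end{proof}

\begin{prop}\label{algebraic}
The local system $L$ underlying a simple constituent of $\cH^i_V$ is defined over a number field and has quasi-unipotent local monodromy. Its Galois conjugates also underlie constituents of $\cH^i_V$.
\end{prop}

\begin{proof}
The group $\mathrm{Aut}(\CC)$ acts on the coefficients of perverse sheaves, and this gives symmetries of the regular class. So the conjugates of $L$ are again constituents. They are finite in number, and hence $L$ is defined over a number field.

For quasi-unipotence we use Brieskorn's argument. Let $\alpha$ be an exponent of the regular connection corresponding to $L$ along a boundary divisor. The construction of $\cH_V$ is algebraic. So for $\tau\in\mathrm{Aut}(\CC)$, the number $\tau(\alpha)$ is an exponent of a constituent for the conjugate variety $X^\tau$. By the first paragraph, $\exp(2\pi i\,\tau(\alpha))$ is algebraic for every $\tau$. This forces $\alpha$ to be algebraic, and then rational by the Gelfond--Schneider theorem.
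\end{proof}

The third symmetry extends Simpson's circle action from semisimple local systems to constructible complexes; compare \cite{KPT} for homotopy types. We use the following results of Mochizuki (\cite{Mo07}, \cite[Chapter 14]{Mo15}).
\begin{itemize}
\item Algebraic mixed twistor $D$-modules on a smooth variety $Z$ form an abelian category $\MTM(Z)$, with an exact faithful functor $\Xi$ to holonomic modules. The categories $D^b\MTM(Z)$ carry the six operations with their adjunctions, compatibly with $\Xi$. On a point one gets the Tannakian category of mixed twistor structures, with fiber functor $\Xi$.
\item Every simple regular holonomic module $P$ is $\Xi(\widetilde P)$ for a pure twistor module $\widetilde P$, which comes from the tame purely imaginary harmonic bundle $(E,\theta,h)$ attached to $P$. This harmonic bundle is unique up to isomorphism.
\end{itemize}
Rotating the twistor parameter by $t\in U(1)$ gives automorphisms $r_t$ of these categories, compatible with external products and direct images. With a suitable orientation, $r_t$ takes $(E,\theta,h)$ to $(E,t\theta,h)$.

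\begin{prop}\label{hodge}
The local system $L$ of Proposition \ref{algebraic} is a direct factor of a polarizable $\QQ$-variation of Hodge structure.
\end{prop}

\begin{proof}
Let $\mc D$ be the quasi-unipotent regular class. Let $\mc T(Z)\subset D^b\MTM(Z)$ be the thick subcategory generated by the $\widetilde P$, for $P$ simple in $\mc D(Z)$, and by their twists by mixed twistor structures. For such $P$ the residues of $\theta$ are nilpotent. So $(E,t\theta,h)$ is again purely imaginary, with the same eigenvalues of local monodromy. Hence $r_t$ preserves $\mc T(Z)$, and $\Xi(r_t\widetilde P)$ is simple.

We claim that $\Xi$ induces an equivalence
\begin{equation}\label{deequiv}
\Ind\mc T(Z)\otimes_{\Ind\mc T(\mathrm{pt})}\mathrm{Vect}\xrightarrow{\ \sim\ }\Ind\mc D(Z).
\end{equation}
The image contains generators, so it suffices to prove full faithfulness. Let $\mathbf O$ be the regular representation of the Tannakian group of $\MTM(\mathrm{pt})$, viewed as an ind-object. We must show that
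\[
R\Hom(A,B\boxtimes\mathbf O)\to R\Hom(\Xi A,\Xi B)
\]
is an isomorphism, and we do so for all $A,B\in D^b\MTM(Z)$. By d\'evissage we may assume that $A=j_!A'$, with $j$ the inclusion of a smooth locally closed subvariety and $A'$ smooth. By adjunction we may assume that $A$ is smooth. Tensoring with its dual, we may assume that $A$ is constant. A further adjunction reduces us to the case of a point, where the statement is Frobenius reciprocity. This proves the claim.

Choose an isomorphism between the fiber functors $\Xi$ and $\Xi\circ r_t$ on $\MTM(\mathrm{pt})$. Then $r_t$ acts on the left side of \eqref{deequiv}, compatibly with closed embeddings. We obtain an automorphism $\Theta_t$ of the diagram $\mc D(X^J)$ with $\Theta_t\Xi\cong\Xi r_t$. It permutes the simple modules, so it is $t$-exact, and it preserves flat bundles and delta modules. It is therefore a symmetry.

By Proposition \ref{fixed}, the divisible group $U(1)$ permutes the constituents of $\cH^i_V$, and so it fixes each of them. The harmonic bundle of $L$ thus satisfies $(E,\theta,h)\cong(E,t\theta,h)$. For $t$ of infinite order, the eigenspaces of such an isomorphism make $L$ a polarized complex variation of Hodge structure (\cite[Lemma 4.1]{Si92}). The same applies to every Galois conjugate of $L$. By the proof of \cite[Theorem 5]{Si92}, an irreducible local system over a number field with this property is a direct factor of a polarizable $\QQ$-variation.
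\end{proof}

\subsection{Deduction of the main theorem}\label{deduction}

\begin{proof}[Proof of Theorem \ref{main}]
For $G=\GL_r$, combine Propositions \ref{hol}, \ref{regular}, \ref{algebraic} and \ref{hodge}.

In general, choose an embedding $G\subset\GL_r$. Every representation of $G^n$ is a summand of one restricted from $\GL_r^n$, so we may assume that $V$ is a representation of $\GL_r^n$. The variety $\GL_r/G$ is affine, and $\cM_G\to\cM_{\GL_r}$ is the derived scheme of flat sections of the associated bundle. Lemma \ref{chiral} gives
\[
\cH_V^{G}\cong\colim_{I\to J}\ \mathrm{pr}_*\,\cH^{\GL_r}_{V\boxtimes W_{I,J}} ,
\]
where $W_{I,J}$ is $\cO(\GL_r/G)^{\boxtimes I}$ restricted to $\GL_r^J$, a direct sum of finite-dimensional representations, and $\mathrm{pr}\colon X^n\times X^J\to X^n$ is the projection.

Consider the complexes whose cohomology sheaves are unions of regular holonomic modules with all simple subquotients as in (2). This class is stable under colimits and direct summands. By Saito \cite{Sa}, the simple modules in question are exactly the simple summands of the $D$-modules underlying polarizable rational Hodge modules. His direct image theorem then shows that the class is stable under projective direct images. It contains the $\cH^{\GL_r}_{V\boxtimes W_{I,J}}$, and therefore it contains $\cH^G_V$.
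\end{proof}

\end{document}
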